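\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\be}{\mathbf e}
\newcommand{\FP}{\mathtt{FP}}
\newcommand{\hH}{\mathrm H}
\newcommand{\sE}{\mathbf E}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sr}{sr}

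\title[Elementary groups over Leavitt algebras]{Property $[T_\infty]$ and finiteness properties\\ for elementary groups over Leavitt algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{20J06, 22D55, 19D06, 16S88, 20E32}
\keywords{higher property T, finiteness properties, Leavitt algebras, Volodin complex}

\begin{document}

\begin{abstract}
Discrete groups with property~T are finitely generated. Kazhdan asked whether, likewise, the higher property~$(T_k)$ implies type~$\FP_k(\Q)$. We show that the answer is negative for every $k\geq2$: there is a finitely generated group, not of type~$\FP_2(\Q)$, whose cohomology with unitary coefficients vanishes in all positive degrees. We call this vanishing property~$[T_\infty]$; to our knowledge, no infinite discrete group was known to have it. We establish it for the elementary groups over the binary Leavitt algebra with coefficients in any finitely generated simple ring of positive characteristic. Consequently, the unit group of the binary Leavitt algebra over~$\F_2$ has property~$[T_\infty]$, and every countable group embeds in a simple group with property~$[T_\infty]$. The main step is a vanishing theorem for the equivariant cohomology of Volodin complexes. It also shows that $\SL_n(\F_q[x_1,\dots,x_d])$ has property~$[T_{n-d-1}]$ for $q\geq5$.
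\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview of the paper}
Following Bader--Sauer~\cite{BS23}, a countable group~$G$ has \emph{property~$[T_k]$} if $\hH^i(G,V)=0$ for all $1\leq i\leq k$ and all unitary representations~$V$. It has \emph{property~$(T_k)$} if this holds whenever $V^G=0$. We write $[T_\infty]$ and $(T_\infty)$ when the respective condition holds for every~$k$. The group~$G$ is of \emph{type~$\FP_k(\Q)$} if the trivial $\Q G$-module~$\Q$ has a projective resolution whose terms of degree at most~$k$ are finitely generated.

For $k=1$ these notions are property~T and finite generation, and the first implies the second. This implication was Kazhdan's original application of property~T. Bader--Sauer record the following question, which Kazhdan put to them~\cite[Question~15]{BS25}:
\begin{center}
\emph{Does property $(T_k)$ imply type $\FP_k(\Q)$?}
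\end{center}
The lattices treated in~\cite{BS23} are of type $\FP_\infty(\Q)$. Marchionna~\cite{Mar26} recently proved both property~$[T_k]$ and type~$\FP_k(\Q)$ for sufficiently thick twin building lattices of $(k+1)$-spherical type, and left Kazhdan's question aside.

In this paper we carry Marchionna's method over from twin buildings to matrix groups over rings, where no building is available. We obtain:
\begin{enumerate}
\item[(a)] infinite groups with property~$[T_\infty]$, including simple ones (\S\ref{sus:introT});
\item[(b)] a group with property~$[T_\infty]$ that is not of type~$\FP_2(\Q)$ (\S\ref{sus:introFP}).
\end{enumerate}
The group in~(b) answers Kazhdan's question for all $k\geq2$ at once. It does so even if the hypothesis is strengthened from~$(T_k)$ to~$[T_k]$.

\subsection{The object of study: elementary groups over Leavitt algebras}
For a ring~$R$, let $\EL_n(R)\leq\GL_n(R)$ be the group generated by the elementary matrices~$e_{ij}(r)$. The \emph{binary Leavitt algebra}~$L_A$ over a ring~$A$ is obtained by adjoining to~$A$ four elements $s_1,s_2,t_1,t_2$ that commute with~$A$, subject to
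\begin{equation}\label{eq:leavitt}
t_is_j=\delta_{ij},\qquad s_1t_1+s_2t_2=1.
\end{equation}
We put
\[
G(A):=\EL_3(L_A).
\]
The relations~\eqref{eq:leavitt} identify the free modules of ranks one and two. It follows that $G(A)\cong\EL_n(L_A)$ for every $n\geq2$. Hence a vanishing theorem for $\EL_n(L_A)$ in a range of degrees that grows with~$n$ gives vanishing for~$G(A)$ in all degrees.

\subsection{Equivariant cohomology of the Volodin complex}
The \emph{Volodin complex}~$\cV_n^\circ(R)$ has vertex set~$\EL_n(R)$. Its simplices are the finite subsets of cosets of the $n!$ unitriangular subgroups. It was introduced to define higher algebraic $K$-theory~\cite{Vol71}. All our results rest on the next theorem.

\begin{mainthm}\label{A}
Let $R$ be a finitely generated ring that has a finite field with at least five elements as a (not necessarily central) subring. Let $n\geq3$ and $G=\EL_n(R)$. Then, for every unitary representation~$V$ of~$G$,
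\[
\hH^i_G(\cV_n^\circ(R),V)=0\qquad\text{for }1\leq i\leq n-2.
\]
\end{mainthm}

The idea we take from~\cite{Mar26} is to filter a building as Abels did~\cite{Abe91}, and to control each step of the filtration by Garland's method~\cite{Gar73} for a finite unipotent group. We implement it as follows.
\begin{enumerate}
\item Using a filtration of~$R$ by finite subgroups, we attach a finite unipotent group to each simplex of the Coxeter complex of type~$\widetilde A_{n-1}$. The associated complex of cosets replaces the building. It has the same equivariant cohomology as~$\cV_n^\circ(R)$.
\item We add the alcoves in order of their distance from a base alcove. The decomposition theorem of Grinbaum-Reizis--Oppenheim~\cite{GRO22}, which refines work of Dymara--Januszkiewicz~\cite{DJ02}, shows that no step contributes in degrees $1,\dots,n-2$.
\end{enumerate}
The finite groups on the base alcove are of the kind used by Ershov--Jaikin-Zapirain~\cite{EJ10} and Kaufman--Oppenheim~\cite{KO18}. It is essential for us that the bound on the field does not depend on~$n$.

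\subsection{Higher properties T and elementary groups}\label{sus:introT}
Garland~\cite{Gar73} and Bader--Sauer~\cite{BS23} proved higher properties~T for lattices in simple algebraic groups, in degrees below the rank. Marchionna~\cite{Mar26} obtained infinite finitely presented simple groups with property~$[T_k]$ for $2\leq k\leq7$; the upper bound comes from the classification of Coxeter systems. In degree one, Ershov--Jaikin-Zapirain~\cite{EJ10} proved property~T for~$\EL_n(R)$, for all $n\geq3$ and all finitely generated rings~$R$. Sauer--Schesler~\cite{SS26} proved it for the simple groups~$nV$ with $n$ large. Each of these results gives, for a fixed group, vanishing in finitely many degrees.

\begin{mainthm}\label{B}
Let $A$ be a finitely generated simple ring of positive characteristic. Then $G(A)$ is an infinite finitely generated group with property~$[T_\infty]$. It contains~$A^\times$ as a group of scalar matrices, its centre is~$Z(A)^\times$, and $G(A)/Z(A)^\times$ is simple.
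\end{mainthm}

To deduce Theorem~\ref{B} from Theorem~\ref{A}, we prove homological stability for the Volodin complexes of~$L_A$. The stable rank of~$L_A$ is infinite, so Suslin's stability theorem~\cite{Sus82} does not apply. We follow Suslin's strategy, and replace the stable rank condition by a general position lemma. For $A=\F_2$ that lemma is due to Khanh~\cite{Kha26}. In the same preprint, Khanh shows that $G(\F_2)\cong L_{\F_2}^\times$ is finitely presented and acyclic for constant coefficients. We rely on~\cite{Kha26} only for this isomorphism and for finite presentability, in the first part of the next statement.

\begin{maincor}\label{C}
\begin{enumerate}
\item The unit group $L_{\F_2}^\times$ is an infinite, finitely presented, simple group with property~$[T_\infty]$.
\item Every countable group embeds in a finitely generated simple group with property~$[T_\infty]$.
\end{enumerate}
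\end{maincor}

For rings of finite stable rank~$\sr(R)$, Suslin's theorem applies directly. We obtain a higher-degree version of the theorem of Ershov--Jaikin-Zapirain for these rings.

\begin{maincor}\label{D}
Let $R$ be as in Theorem~\ref{A}, let $k\geq1$, and let $n\geq k+\max\{2,\sr(R)\}$. Then $\EL_n(R)$ has property~$(T_k)$. Moreover, $\SL_n(\F_q[x_1,\dots,x_d])$ has property~$[T_{n-d-1}]$ for all $q\geq5$, $d\geq1$ and $n\geq d+2$.
\end{maincor}

For $d=1$ and $q$ large compared with~$n^2$, the last assertion also follows from~\cite{Mar26}. Our method needs finite root groups, and gives nothing for rings of characteristic zero.

\subsection{Finiteness properties and Kazhdan's question}\label{sus:introFP}
It is announced in~\cite[Example~14]{BS25} that property~$[T_2]$ does not imply finite presentability. The groups considered there are of type~$\FP_\infty(\Q)$, so they do not decide Kazhdan's question.

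\begin{mainthm}\label{E}
\begin{enumerate}
\item There is a finitely generated group with property~$[T_\infty]$ that is not of type~$\FP_2(\Q)$.
\item There is a finitely generated simple group~$\Gamma$ with property~$(T_\infty)$ such that $\hH_2(\Gamma,\Q)$ is infinite-dimensional.
\end{enumerate}
\end{mainthm}

Dividing by a large centre is a classical way to destroy finite presentability; see Hall~\cite{Hal54} and, for Kazhdan groups, \cite[\S3.4]{BHV08}. Part~(2) comes from applying it to~$G(A)$. Such a quotient has non-zero cohomology with constant coefficients, so part~(1) needs more. There we let a second group with property~$[T_\infty]$ act on~$A$, in such a way that one of its central elements squares every element of the subgroup we divide by. This dilation kills all the unitary cohomology that the quotient would otherwise acquire.

\section{Conventions and preliminaries}

\subsection{General conventions and notation}
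Throughout:
\begin{itemize}
\item Groups are discrete, and $[n]:=\{1,\dots,n\}$.
\item Rings are associative, unital and non-zero, and subrings contain~$1$. ``Finitely generated'' means finitely generated as a ring.
\item $R^n$ is the right module of columns, with basis $\be_1,\dots,\be_n$. The matrix units are denoted by~$E_{ij}$, and $e_{ij}(r)=1+rE_{ij}$.
\item Homology has coefficients in~$\Q$, and $\Hom$ denotes $\Q$-linear maps. For an abelian group~$M$ we write $M_\Q=M\otimes\Q$.
\end{itemize}
For distinct $i,j,k$ we have $[e_{ij}(r),e_{jk}(r')]=e_{ik}(rr')$. Hence, for $n\geq3$, the group $\EL_n(R)$ is perfect, and it is finitely generated if $R$ is.

\subsection{Group cohomology}
The following facts are standard; see~\cite{Bro82}.

\begin{fact}\label{fact:coho}
Let $G$ be a group and $Y$ a $\Q G$-module.
\begin{enumerate}
\item If $G$ acts trivially on a vector space~$P$, then $\hH^i(G,\Hom(P,Y))\cong\Hom(P,\hH^i(G,Y))$.
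\item If $z\in G$ is central and $z-1$ is bijective on~$Y$, then $\hH^i(G,Y)=0$ for all $i\geq0$.
\item For $N\trianglelefteq G$ there is a spectral sequence $\sE_2^{ij}=\hH^i(G/N,\hH^j(N,Y))\Rightarrow\hH^{i+j}(G,Y)$. If $N$ is abelian and acts trivially on~$Y$, then $\hH^j(N,Y)\cong\Hom(\bigwedge^jN_\Q,Y)$ as $G/N$-modules.
\item Let $\sE_2^{ij}\Rightarrow\hH^{i+j}$ be a first-quadrant spectral sequence, and fix~$i$. If $\sE_2^{i-j-1,j}=0$ for $1\leq j\leq i-1$, then $\sE_2^{i0}$ embeds in~$\hH^i$.
\end{enumerate}
\end{fact}

By~(3), property~$[T_\infty]$ is closed under extensions of groups.

\begin{lem}\label{lem:FP2}
Let $M$ be an abelian normal subgroup of a finitely generated group~$\widetilde\Gamma$. If $\Gamma=\widetilde\Gamma/M$ is of type~$\FP_2(\Q)$, then $M_\Q$ is a finitely generated $\Q\Gamma$-module.
\end{lem}
\begin{proof}
Let $F$ be a free group of finite rank~$d$ that maps onto~$\widetilde\Gamma$, and let $N=\ker(F\to\Gamma)$. The relation module fits in an exact sequence
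\[
0\to(N^{\mathrm{ab}})_\Q\to(\Q\Gamma)^d\to\Q\Gamma\to\Q\to0.
\]
By Schanuel's lemma it is finitely generated. It surjects onto~$M_\Q$.
\end{proof}

\subsection{Cosine matrices}
Let $(\cH_s)_{s\in S}$ be a finite family of closed subspaces of a Hilbert space~$\cH$. For $J\subseteq S$ put
\[
\cH_J:=\bigcap_{s\in J}\cH_s,\qquad \cH^J:=\cH_J\cap\bigcap_{I\supsetneq J}\cH_I^\perp,
\]
with $\cH_\emptyset=\cH$. Let $p_J$ be the orthogonal projection onto~$\cH_J$. For $s\neq t$, the cosine of the angle between $\cH_s$ and~$\cH_t$ is $c_{st}:=\|p_sp_t-p_{\{s,t\}}\|$. The \emph{cosine matrix} of the family has diagonal entries~$1$ and off-diagonal entries~$-c_{st}$.

\begin{thm}[{\cite[Theorem~2.6]{GRO22}}]\label{thm:GRO}
If the cosine matrix is positive definite, then $\cH_J=\bigoplus_{I\supseteq J}\cH^I$ for every $J\subseteq S$. The direct sum need not be orthogonal.
\end{thm}

\section{Volodin complexes}
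In this section $R$ is an arbitrary ring.

\subsection{Definitions and relation with $K$-theory}
Let $I$ be a finite set of positive integers, and let $\GL_I(R)$ be the group of invertible matrices indexed by~$I$. For a total order~$\sigma$ on~$I$, put
\[
T^\sigma:=\{g\in\GL_I(R)\mid g_{ii}=1\text{ for all }i,\text{ and }g_{ij}=0\text{ if }j<_\sigma i\}.
\]
Let $\cV_I=\cV_I(R)$ be the simplicial complex with vertex set~$\GL_I(R)$ whose simplices are the finite subsets of the cosets~$gT^\sigma$. The group $\GL_I(R)$ acts on it by left multiplication. If $I\subseteq J$ then $\cV_I\subseteq\cV_J$. We write $\cV_n=\cV_{[n]}$ and $\cV_\infty=\bigcup_n\cV_n$. A superscript~$\circ$ denotes the component of the identity, so $\cV_n^\circ$ has vertex set~$\EL_n(R)$.

The literature usually works with the simplicial set of tuples of vertices that lie in a common simplex. This has the same homotopy type.

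\begin{thm}[Suslin]\label{thm:Suslin}
\begin{enumerate}
\item \textup{\cite{Sus81}; see also \cite[\S11.2]{Lod92}.} The complex $\cV_\infty(R)$ is homotopy equivalent to the loop space of $B\GL(R)^+$. In particular, $\pi_j(\cV_\infty(R))\cong K_{j+1}(R)$.
\item \textup{\cite{Sus82}.} The map $\pi_j(\cV_n(R))\to\pi_j(\cV_{n+1}(R))$ is surjective for $n\geq\sr(R)+j$ and bijective for $n\geq\sr(R)+j+1$. Here fields have stable rank~$1$.
\end{enumerate}
\end{thm}

Part~(2) is used only for Corollary~\ref{D}.

Let $G=\EL_n(R)$, and let $C_\bullet$ be the rational chain complex of ordered chains of~$\cV_n^\circ$. A basis of~$C_a$ is given by the tuples $(g_0,\dots,g_a)\in G^{a+1}$ that lie in a common coset~$gT^\sigma$. Each $C_a$ is a free $\Q G$-module. For a $\Q G$-module~$V$, the \emph{equivariant cohomology} $\hH_G^\bullet(\cV_n^\circ,V)$ is the cohomology of $\Hom_G(C_\bullet,V)$. It comes with the usual spectral sequence
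\begin{equation}\label{eq:SS}
\sE_2^{ij}=\hH^i\big(G,\Hom(\hH_j(\cV_n^\circ),V)\big)\Rightarrow\hH_G^{i+j}(\cV_n^\circ,V).
\end{equation}

\subsection{Two contiguity lemmas}
Arguments of the following kind go back to~\cite{Sus82}. Two simplicial maps $f,f'$ are \emph{contiguous} if $f(F)\cup f'(F)$ is a simplex for every simplex~$F$. Contiguous maps agree on homology.

\begin{lem}\label{lem:contig}
Let $n\geq2$, $i\in[n]$ and $j\geq0$. The image of $\hH_j(\cV_{[n]\setminus\{i\}})\to\hH_j(\cV_n)$ is fixed pointwise by~$\EL_n(R)$, and it does not depend on~$i$.
\end{lem}
\begin{proof}
Let $N$ be one of the groups $\langle e_{il}(R)\mid l\neq i\rangle$ and $\langle e_{li}(R)\mid l\neq i\rangle$. Both are normalised by $\GL_{[n]\setminus\{i\}}(R)$, and together they generate~$\EL_n(R)$. Let $u\in N$, and let $F\subseteq gT^\sigma$ be a simplex of~$\cV_{[n]\setminus\{i\}}$. Then $F\cup uF\subseteq gNT^\sigma=gT^{\sigma'}$, where $\sigma'$ extends~$\sigma$ by putting~$i$ first or last. So the inclusion is contiguous to its translate by~$u$. This proves the first claim.

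For the second claim, let $i<n$ and $c,u\in\GL_n(R)$. The maps $g\mapsto gc$ and $g\mapsto gcu$ from $\cV_{n-1}$ to~$\cV_n$ are simplicial and contiguous provided that, for every order~$\sigma$ on~$[n-1]$, some $T^{\sigma'}$ contains both $c^{-1}T^\sigma c$ and~$u$. Put $a=e_{in}(1)$, $b=e_{ni}(-1)$ and $w=aba$. Thus $w$ is a signed permutation matrix exchanging $i$ and~$n$. The condition holds in the following three cases.
\begin{itemize}
\item $(c,u)=(1,a)$. Put $n$ last.
\item $(c,u)=(a,b)$. We have $a^{-1}ta=t+(t-1)E_{in}$ for $t\in T^\sigma$. Insert $n$ immediately before~$i$.
\item $(c,u)=(w,a^{-1})$. The group $w^{-1}T^\sigma w$ is a unitriangular group on $[n]\setminus\{i\}$. Put $i$ first.
\end{itemize}
Since $ab=wa^{-1}$, the maps $g\mapsto g$ and $g\mapsto gw$ agree on homology. By the first claim, so do $g\mapsto g$ and $g\mapsto w^{-1}gw$. The last map is an isomorphism of $\cV_{n-1}$ onto~$\cV_{[n]\setminus\{i\}}$.
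\end{proof}

For $I\subseteq[n]$, put $P_I:=\{g\in\GL_n(R)\mid g\be_i=\be_i\text{ for all }i\in I\}$.

\begin{lem}\label{lem:affine}
The inclusion of $\cV_{[n]\setminus I}$ in the full subcomplex of~$\cV_n$ spanned by~$P_I$ is an isomorphism on homology.
\end{lem}
\begin{proof}
Let $\pi\colon P_I\to\GL_{[n]\setminus I}(R)$ be the projection onto the diagonal block, and let $N=\ker\pi$. A simplex $F\subseteq P_I$ lies in $g(T^\sigma\cap P_I)$ for some $g\in P_I$ and some~$\sigma$. Let $\tau$ be the restriction of~$\sigma$ to $[n]\setminus I$. Then
\[
\pi(F)\subseteq\pi(g)T^\tau\qquad\text{and}\qquad F\cup\pi(F)\subseteq\pi(g)T^\tau N.
\]
The group $T^\tau N$ is unitriangular for any extension of~$\tau$ that puts~$I$ first. So $\pi$ is a simplicial retraction, contiguous to the identity.
\end{proof}

\section{Volodin complexes and higher properties T}
In this section $n\geq3$, the ring~$R$ is finitely generated, $\F\subseteq R$ is a finite field with $q\geq5$ elements, and $G=\EL_n(R)$.

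\subsection{Finite unipotent groups indexed by an apartment}
Put $R_0=\F$. Let $R_1$ be the $\F$-sub-bimodule of~$R$ generated by~$1$ and a finite set of ring generators. Let $R_m$ be the additive span of the products of $m$ elements of~$R_1$. Each $R_m$ is a finite $\F$-bimodule, and
\begin{equation}\label{eq:filtr}
R_0\subseteq R_1\subseteq\cdots,\qquad\bigcup_mR_m=R,\qquad R_aR_b=R_{a+b},
\end{equation}
where $R_aR_b$ denotes the additive span of the products.

Let $\bbA=\R^n/\R(1,\dots,1)$. The \emph{roots} are the affine functions
\[
\alpha_{ijm}(x)=m-x_i+x_j\qquad(i\neq j,\ m\in\Z).
\]
Their zero sets cut $\bbA$ into open simplices, forming the Coxeter complex~$\Sigma$ of type~$\widetilde A_{n-1}$. The simplices of dimension $n-1$ are called \emph{alcoves}. We fix the alcove
\[
C_0=\{x_1<\dots<x_n<x_1+1\}.
\]
Let $\Phi^+$ be the set of roots that are positive on~$C_0$. Explicitly, $\alpha_{ijm}\in\Phi^+$ if and only if $m\geq0$ when $i<j$, and $m\geq1$ when $i>j$. For $\alpha=\alpha_{ijm}\in\Phi^+$ and $x\in\bbA$, define
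\[
\mathfrak n_\alpha:=R_mE_{ij},\qquad U_\alpha:=1+\mathfrak n_\alpha,\qquad
\mathfrak n_x:=\sum_{\alpha\in\Phi^+,\ \alpha(x)\leq0}\mathfrak n_\alpha,\qquad U_x:=1+\mathfrak n_x.
\]

\begin{lem}\label{lem:Ux}
\begin{enumerate}
\item $U_x$ is a finite subgroup of some~$T^\sigma$. It is generated by the groups~$U_\alpha$ with $\alpha\in\Phi^+$ and $\alpha(x)\leq0$.
\item For a finite set $F\subseteq G$, the set $\bbA_F:=\{x\mid F\subseteq U_x\}$ is a convex subcomplex of~$\Sigma$. It is non-empty if and only if $F$ lies in some~$T^\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Only finitely many $\alpha\in\Phi^+$ satisfy $\alpha(x)\leq0$. Suppose that $\alpha_{ijm}$ and $\alpha_{jkm'}$ are two of them. Then $i\neq k$, for otherwise their sum would be the constant $m+m'\geq1$. Their sum $\alpha_{i,k,m+m'}$ lies in~$\Phi^+$ and is non-positive at~$x$. Hence the pairs $(i,j)$ that occur form a strict partial order, and $\mathfrak n_x$ is closed under multiplication. So $U_x$ is a finite subgroup of~$T^\sigma$, for any $\sigma$ extending that order. Clearing the entries of a matrix one superdiagonal at a time gives the statement on generators.

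(2) We have $g\in U_x$ if and only if $g$ has diagonal entries~$1$ and $x_i-x_j\geq m_{ij}$ for each non-zero off-diagonal entry~$g_{ij}$. Here $m_{ij}$ is the least~$m$ with $\alpha_{ijm}\in\Phi^+$ and $g_{ij}\in R_m$. These conditions define a convex subcomplex. If $F\subseteq T^\sigma$, they hold as soon as $x_i-x_j$ is large for all $i<_\sigma j$. The converse follows from~(1).
\end{proof}

The group~$U_x$ depends only on the open simplex~$\tau$ containing~$x$, so we may write $U_\tau$ and~$\mathfrak n_\tau$. If $\tau'$ is a face of~$\tau$, then $U_\tau\leq U_{\tau'}$.

We recall some standard geometry of~$\Sigma$; see~\cite{AB08}. Every alcove has the form
\[
C=\{x\mid\beta_r(x)>0\text{ for all }r\in\Z/n\},\qquad\beta_r=\alpha_{i_r,i_{r+1},m_r},
\]
where $r\mapsto i_r$ is a bijection $\Z/n\to[n]$. Its faces are indexed by the proper subsets $J$ of $\{\beta_1,\dots,\beta_n\}$: the face~$C_J$ is the one on which exactly the $\beta_r\in J$ vanish. Up to sign, the roots vanishing on~$C_J$ are the sums $\beta_r+\beta_{r+1}+\dots+\beta_{r'}$ of cyclically consecutive members of~$J$. Put
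\[
\Pi(C):=\{\beta_1,\dots,\beta_n\}\cap\Phi^+.
\]
This set corresponds to the walls of~$C$ that do not separate $C$ from~$C_0$. Among the alcoves having a given simplex~$\tau$ as a face, exactly one has minimal gallery distance from~$C_0$. It is characterised as the alcove~$C$ such that
\begin{equation}\label{eq:gate}
\tau=C_J\quad\text{for some }J\subseteq\Pi(C).
\end{equation}

\begin{lem}\label{lem:local}
Let $C$ be an alcove and let $J\subseteq\Pi(C)$ with $|J|<n$. Then $U_{C_J}$ is generated by~$U_C$ and the groups $U_\beta$ with $\beta\in J$. Moreover, $U_C$ is normal in~$U_{C_J}$.
\end{lem}
\begin{proof}
Suppose that $\alpha\in\Phi^+$ vanishes on~$C_J$. Since $J\subseteq\Phi^+$, it is $\alpha$, and not~$-\alpha$, that is a sum of consecutive members of~$J$. In particular $\alpha$ is positive on~$C$. By~\eqref{eq:filtr} and the commutator relation, $U_\alpha\leq\langle U_\beta\mid\beta\in J\rangle$.

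Every other $\alpha\in\Phi^+$ has the same sign on~$C_J$ as on~$C$. The first claim now follows from Lemma~\ref{lem:Ux}(1). We also see that $\mathfrak n_C$ is the sum of the~$\mathfrak n_\alpha$ with $\alpha\in\Phi^+$ strictly negative on~$C_J$. This is a two-sided ideal of~$\mathfrak n_{C_J}$, which proves the second claim.
\end{proof}

\subsection{The cosine matrix of an alcove}
The next estimate is a variant of the one for nilpotent groups of class two in~\cite[\S4]{EJ10}. We include a proof because $\F$ need not be central.

\begin{lem}\label{lem:heis}
Let $i,j,k$ be distinct, $X=e_{ij}(R_a)$ and $Y=e_{jk}(R_b)$. In every unitary representation~$\cH$ of $\langle X,Y\rangle$, the cosine of the angle between the spaces of $X$-fixed and of $Y$-fixed vectors is at most~$q^{-1/2}$.
\end{lem}
\begin{proof}
Let $p_X$ and $p_Y$ be the averaging projections. The group $e_{ik}(R_{a+b})$ is finite and central in $\langle X,Y\rangle$, so we may assume that it acts by a character~$\chi$ of~$R_{a+b}$. If $\chi$ is trivial, then $p_X$ and $p_Y$ commute and the cosine is zero.

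Otherwise, $M:=\{r\in R_a\mid\chi(rr')=1\text{ for all }r'\in R_b\}$ is a proper right $\F$-subspace of~$R_a$, so it has index at least~$q$. For $r\in R_a$, the commutator relation gives
\[
p_Y\,e_{ij}(r)\,p_Y=\Big(\frac1{|R_b|}\sum_{r'\in R_b}\chi(-rr')\Big)e_{ij}(r)\,p_Y,
\]
which vanishes unless $r\in M$. Averaging over~$r$ yields $\|p_Xp_Y\|^2=\|p_Yp_Xp_Y\|\leq1/q$.
\end{proof}

\begin{prop}\label{prop:alcove}
Let $V$ be a unitary representation of~$G$ and let $C$ be an alcove. There are subspaces $\cH^I\subseteq V$, for $I\subseteq\Pi(C)$, such that
\[
V^{U_{C_J}}=\bigoplus_{J\subseteq I\subseteq\Pi(C)}\cH^I\qquad\text{for all }J\subseteq\Pi(C)\text{ with }|J|<n.
\]
\end{prop}
\begin{proof}
Put $\cH=V^{U_C}$. By Lemma~\ref{lem:local}, each $U_\beta$ with $\beta\in\Pi(C)$ preserves~$\cH$. Let $\cH_\beta\subseteq\cH$ be its space of fixed vectors. The same lemma gives $\cH_J=V^{U_{C_J}}$.

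If $\beta_r$ and $\beta_{r'}$ are not cyclically adjacent, then $U_{\beta_r}$ and $U_{\beta_{r'}}$ commute and the corresponding cosine is zero. If they are adjacent, Lemma~\ref{lem:heis} bounds the cosine by $q^{-1/2}<1/2$. So the cosine matrix of $(\cH_\beta)_{\beta\in\Pi(C)}$ is symmetric and strictly diagonally dominant, hence positive definite. Apply Theorem~\ref{thm:GRO}.
\end{proof}

\subsection{The vanishing theorem}
\begin{proof}[Proof of Theorem~\ref{A}]
Orient the simplices of~$\Sigma$, and let $\Sigma(b)$ be the set of $b$-simplices. Consider the chain complex
\[
D_b:=\bigoplus_{\tau\in\Sigma(b)}\Q[G/U_\tau],\qquad\partial(gU_\tau)=\sum_{\tau'}[\tau:\tau']\,gU_{\tau'},
\]
where $[\tau:\tau']$ denotes the incidence number. Its terms are projective $\Q G$-modules, because the groups~$U_\tau$ are finite.

\smallskip\noindent
\textbf{Step 1.} \emph{The complexes $D_\bullet$ and $C_\bullet$ are $G$-equivariantly chain homotopy equivalent.}

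Let $B_{ab}$ be the vector space whose basis consists of the symbols $(g_0,\dots,g_a;\tau)$ with $g_l\in G$, $\tau\in\Sigma(b)$ and $g_0U_\tau=\dots=g_aU_\tau$. The two simplicial boundary maps make $B_{\bullet\bullet}$ a double complex of free $\Q G$-modules. It has equivariant augmentations onto $D_\bullet$ and onto~$C_\bullet$.

For fixed $\tau$ and a fixed coset~$gU_\tau$, the tuples range over all tuples in a non-empty set, and they form an acyclic complex. For a fixed tuple, $\tau$ ranges over the simplices of~$\bbA_F$, where $F=\{g_0^{-1}g_l\mid0\leq l\leq a\}$. By Lemma~\ref{lem:Ux}(2), this complex is contractible if the tuple is a basis element of~$C_a$, and empty otherwise. Hence both augmentations are quasi-isomorphisms from the total complex. All three complexes are non-negatively graded and projective, so Step~1 follows.

\smallskip
Thus $\hH_G^\bullet(\cV_n^\circ,V)$ is the cohomology of
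\[
\Hom_G(D_b,V)=\prod_{\tau\in\Sigma(b)}V^{U_\tau}.
\]
In the rest of the proof, a \emph{cochain} on a subcomplex of~$\Sigma$ is a simplicial $V$-valued cochain whose value on each~$\tau$ lies in~$V^{U_\tau}$.

List the alcoves as $C_0,C_1,C_2,\dots$ in order of non-decreasing gallery distance from~$C_0$. Let $\Sigma_l$ be the union of the closures of $C_0,\dots,C_l$, and let $\Sigma_{-1}=\emptyset$. Let $\mathcal K_l$ be the complex of cochains on~$\Sigma_l$ that vanish on~$\Sigma_{l-1}$.

\smallskip\noindent
\textbf{Step 2.} \emph{For every $l\geq0$, the complex $\mathcal K_l$ is exact in degrees $1,\dots,n-2$.}

Put $C=C_l$. By~\eqref{eq:gate}, the simplices of $\Sigma_l\setminus\Sigma_{l-1}$ are the faces~$C_J$ with $J\subseteq\Pi(C)$ and $|J|<n$. By Proposition~\ref{prop:alcove}, $\mathcal K_l$ is a direct sum of complexes indexed by the subsets $I\subseteq\Pi(C)$. The summand of index~$I$ consists of the $\cH^I$-valued cochains supported on the faces~$C_J$ with $J\subseteq I$. There are three cases.
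\begin{itemize}
\item If $I=\emptyset$, the summand is concentrated in degree $n-1$.
\item If $0<|I|<n$, it is a shift of the augmented cochain complex of the link of~$C_I$ in the closed simplex~$\overline C$. This link is a non-empty simplex, so the summand is exact.
\item If $|I|=n$, it is the cochain complex of~$\overline C$ with constant coefficients. Its cohomology lies in degree~$0$.
\end{itemize}

\smallskip\noindent
\textbf{Step 3.} \emph{Conclusion.}

Let $c$ be a cocycle on~$\Sigma$ of degree $1\leq i\leq n-2$. Suppose that $b$ is a cochain on~$\Sigma_{l-1}$ with $db=c$ there. Extend $b$ by zero to~$\Sigma_l$. Then $c|_{\Sigma_l}-db$ is a cocycle of~$\mathcal K_l$. By Step~2 it equals $db'$ for some $b'\in\mathcal K_l$. So $b+b'$ is a primitive of~$c$ on~$\Sigma_l$ that extends~$b$. By induction on~$l$, the cocycle~$c$ has a primitive on all of~$\Sigma$.
\end{proof}

\subsection{A criterion for higher properties T}

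\begin{prop}\label{prop:crit}
Let $R$ be as in Theorem~\ref{A} and let $1\leq k\leq n-2$. Assume that $\hH_j(\cV_n^\circ)\to\hH_j(\cV_\infty^\circ)$ is injective for $1\leq j\leq k-1$. Then $\EL_n(R)$ has property~$(T_k)$. If in addition $K_i(R)_\Q=0$ for $2\leq i\leq k$, then $\EL_n(R)$ has property~$[T_k]$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:contig}, the group $G=\EL_n(R)$ acts trivially on the image of $\hH_j(\cV_n^\circ)$ in $\hH_j(\cV_{n+1})$. By the injectivity assumption, it acts trivially on $\hH_j(\cV_n^\circ)$ for $j\leq k-1$. For these~$j$, the terms of~\eqref{eq:SS} are therefore
\[
\sE_2^{ij}=\Hom\big(\hH_j(\cV_n^\circ),\hH^i(G,V)\big).
\]
Let $V$ be unitary with $V^G=0$, let $1\leq i\leq k$, and assume that $\hH^{i'}(G,V)=0$ for all $i'<i$. By Fact~\ref{fact:coho}(4), $\hH^i(G,V)$ embeds in $\hH_G^i(\cV_n^\circ,V)$, which vanishes by Theorem~\ref{A}. Property~$(T_k)$ follows by induction.

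Under the additional assumption, Theorem~\ref{thm:Suslin}(1) shows that $\cV_\infty^\circ$ is a connected H-space whose homotopy groups are torsion in degrees $1,\dots,k-1$. Its rational homology vanishes in those degrees, and hence so does that of~$\cV_n^\circ$. Now Fact~\ref{fact:coho}(4) and Theorem~\ref{A} apply to every unitary~$V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
By Theorem~\ref{thm:Suslin}(2), the inclusion $\cV_n^\circ\subseteq\cV_\infty^\circ$ is bijective on~$\pi_j$ for $j\leq k-1$ and surjective on~$\pi_k$. So it is bijective on~$\hH_j$ for $j\leq k-1$, and Proposition~\ref{prop:crit} applies.

Let $R=\F_q[x_1,\dots,x_d]$. Then $\sr(R)\leq d+1$ by~\cite{Bas68}, and $\EL_n(R)=\SL_n(R)$ for $n\geq3$ by~\cite{Sus77}. Finally, $K_i(R)\cong K_i(\F_q)$ is finite for $i\geq1$ by~\cite{Qui72,Qui73}.
\end{proof}

\section{Leavitt algebras and property $[T_\infty]$}
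In this section $A$ is a finitely generated simple ring of positive characteristic~$p$, which is necessarily a prime. We put $R=L_A=A\otimes_{\F_p}L_{\F_p}$. This ring is finitely generated.

\subsection{Ring-theoretic properties}
By~\eqref{eq:leavitt}, the map $(a,b)\mapsto s_1a+s_2b$ is an isomorphism of right modules $R^2\to R$. Hence $R^m\cong R$ as modules and $M_m(R)\cong R$ as rings, for all $m\geq1$. In particular $R$ has a subring isomorphic to~$\F_{p^m}$ for every~$m$. So $R$ is infinite and satisfies the hypotheses of Theorem~\ref{A}.

\begin{lem}\label{lem:K}
$K_i(R)_\Q=0$ for all $i\geq1$.
\end{lem}
\begin{proof}
For every ring~$A$, Ara--Brustenga--Corti\~nas~\cite{ABC09} give a long exact sequence in homotopy $K$-theory
\[
\cdots\to KH_i(A)\xrightarrow{\,1-2\,}KH_i(A)\to KH_i(L_A)\to KH_{i-1}(A)\to\cdots.
\]
So $KH_i(R)=0$. For every $\F_p$-algebra~$R$ one has $K_i(R)[1/p]\cong KH_i(R)[1/p]$, by Weibel~\cite{Wei89}.
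\end{proof}

The next lemma says that $R$ is purely infinite simple; see~\cite{AGP02}. Its proof is the usual reduction argument for Leavitt algebras.

\begin{lem}\label{lem:pis}
For every non-zero $x\in R$ there are $b,c\in R$ with $bxc=1$.
\end{lem}
\begin{proof}
For a word $w=w_1\cdots w_r$ in $\{1,2\}$, put $s_w=s_{w_1}\cdots s_{w_r}$ and $t_w=t_{w_r}\cdots t_{w_1}$. Write $x$ as a finite sum of terms $as_ut_v$ with $a\in A$, and let $r$ bound the lengths of the words~$v$. Since $\sum_{|w|=r}s_wt_w=1$, there is a word~$w$ of length~$r$ with $y:=xs_w\neq0$. We have $y=\sum_ua_us_u$ with $a_u\in A$.

Choose a shortest~$u$ with $a_u\neq0$. Then $t_uy=a_u+\sum_{v\neq\emptyset}a_{uv}s_v$. Let $l$ bound the lengths of the words~$v$ that occur here, and let $z=1^l2$. Then $z$ is not a prefix of~$vz$, so $t_zs_vs_z=0$. Hence $t_zt_uys_z=a_u$.

As $A$ is simple, $\sum_{i=1}^mb_ia_uc_i=1$ for some $b_i,c_i\in A$. For distinct words $w^1,\dots,w^m$ of equal length, we get $(\sum_ib_it_{w^i})\,a_u\,(\sum_is_{w^i}c_i)=1$.
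\end{proof}

We now extend Khanh's general position lemma~\cite[\S3]{Kha26} from $L_{\F_2}$ to~$R$, by a different argument. Note that a product of left invertible elements is left invertible.

\begin{lem}\label{lem:generic}
Let $\phi_1,\dots,\phi_m\colon R^n\to R$ be non-zero homomorphisms of right modules. There is $v\in R^n$ such that every $\phi_j(v)$ is left invertible.
\end{lem}
\begin{proof}
We first observe the following.
\begin{itemize}
\item[$(*)$] For every finite $F\subseteq R$ there is a left invertible~$t$ such that each $ft$, $f\in F$, is zero or left invertible.
\end{itemize}
Indeed, start with $t=1$ and treat the elements of~$F$ in turn. If $ft\neq0$, choose $b,c$ with $bftc=1$ and replace $t$ by~$tc$. As $c$ is left invertible, the elements already treated keep their property.

Since $R^n\cong R$, we may assume that $n=1$ and $\phi_j(v)=a_jv$ with $a_j\neq0$. We argue by induction on~$m$, the case $m=0$ being empty. Suppose that $a_jx$ is left invertible for $j<m$. If $a_mx\neq0$, choose $b,c$ with $ba_mxc=1$ and take $v=xc$.

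Assume now that $a_mx=0$. Choose $y$ with $a_my$ left invertible, and a finite subfield $\F'\subseteq R$ with at least $m$ elements. Let $t$ be given by~$(*)$ for the elements $a_j(x\lambda+y)$, where $j<m$ and $\lambda\in\F'$. For $j<m$ and $\lambda\neq\mu$ in~$\F'$, the element $a_jx(\lambda-\mu)t$ is left invertible, hence non-zero. So, for each $j<m$, at most one~$\lambda$ satisfies $a_j(x\lambda+y)t=0$. Choose $\lambda$ avoiding these values, and put $v=(x\lambda+y)t$. Then $a_jv$ is left invertible for $j<m$, and so is $a_mv=a_myt$.
\end{proof}

\subsection{The complex of frames}
Let $\cF_n$ be the simplicial complex whose simplices are the sets
\[
s(g,I):=\{(i,g\be_i)\mid i\in I\},\qquad g\in\GL_n(R),\ I\subseteq[n].
\]
We call $i$ the \emph{type} of the vertex $(i,v)$.

More generally, consider a simplicial complex whose vertices have types in a finite set~$S$, distinct vertices of a simplex having distinct types. For $0\leq d<|S|$, consider the following condition.
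\begin{itemize}
\item[$(\mathrm E_d)$] Let $l\in S$, and take finitely many simplices, each with at most $d$ vertices and none of type~$l$. Then there is a vertex of type~$l$ that spans a simplex with each of them.
\end{itemize}

\begin{lem}\label{lem:ext}
A complex satisfying $(\mathrm E_d)$ has vanishing reduced homology in degrees at most $d-1$. If $d\geq2$, it is simply connected.
\end{lem}
\begin{proof}
We argue by induction on~$d$. If $d=0$, the complex is non-empty. Let $d\geq1$ and fix $l\in S$. The link of a vertex of type~$l$ satisfies $(\mathrm E_{d-1})$, with types in $S\setminus\{l\}$.

Write a reduced cycle of degree $r\leq d-1$ as $z=z'+\sum_vv*z_v$, where $v$ ranges over vertices of type~$l$ and $z'$ involves no such vertex. Each $z_v$ is a reduced cycle in the link of~$v$. By induction, $z_v=\partial y_v$ in that link. So $z$ is homologous to $z'+\sum_vy_v$, which involves no vertex of type~$l$. By~$(\mathrm E_d)$ this cycle lies in a cone, so it is a boundary.

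If $d\geq2$, the links of the vertices of type~$l$ are connected. Hence every edge loop is freely homotopic to one that avoids those vertices, and such a loop lies in a cone.
\end{proof}

\begin{prop}\label{prop:frames}
Let $n\geq4$. Then $\cF_n$ is simply connected, its reduced homology vanishes in degrees at most $n-3$, and $\EL_n(R)$ is transitive on the vertices of each type.
\end{prop}
\begin{proof}
If $m\geq2$, a vector of~$R^m$ with a left invertible entry lies in the $\EL_m(R)$-orbit of every basis vector. Indeed, one row operation makes another entry equal to~$1$, and this entry can then be used to clear the rest.

We verify $(\mathrm E_{n-2})$. Take finitely many simplices $s(g,I)$ with $|I|\leq n-2$ and $l\notin I$. By Lemma~\ref{lem:generic}, there is $v\in R^n$ such that the $l$-th entry of $g^{-1}v$ is left invertible for each of them. By the previous paragraph, the part of~$g^{-1}v$ indexed by $[n]\setminus I$ is the $l$-th column of a matrix in $\GL_{[n]\setminus I}(R)$. Hence $g^{-1}v=h\be_l$ for some $h\in P_I$, and
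\[
s(g,I)\cup\{(l,v)\}=s(gh,I\cup\{l\}).
\]
Lemma~\ref{lem:ext} gives the first two claims.

Let $g\in\GL_n(R)$ and $i\in[n]$. Choose $v$ such that both $v$ and $g^{-1}v$ have a left invertible entry. Then $v=u\be_i$ and $g^{-1}v=u'\be_i$ with $u,u'\in\EL_n(R)$, so $u^{-1}gu'\in P_{\{i\}}$. The group~$P_{\{i\}}$ is generated by elementary matrices and $\GL_{[n]\setminus\{i\}}(R)$. It normalises $\EL_n(R)$, by the first lines of the proof of Lemma~\ref{lem:contig}. Thus $g\in\EL_n(R)P_{\{i\}}$, and $g\be_i\in\EL_n(R)\be_i$.
\end{proof}

\subsection{Homological stability}

\begin{thm}\label{thm:stab}
For every $j\geq0$, the map $\hH_j(\cV_{n-1}(R))\to\hH_j(\cV_n(R))$ is bijective for all sufficiently large~$n$.
\end{thm}
\begin{proof}
For a simplex $s=s(g,I)$ of~$\cF_n$, let $\cV(s)$ be the full subcomplex of~$\cV_n$ spanned by~$gP_I$. The group~$T^\sigma$ fixes~$\be_i$ when $i$ is the first element of~$\sigma$. Therefore the subcomplexes~$\cV(v)$, with $v$ a vertex of~$\cF_n$, cover~$\cV_n$. The nerve of this cover is~$\cF_n$, and the intersections are the~$\cV(s)$. We obtain a Mayer--Vietoris spectral sequence
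\[
\sE^1_{ab}=\bigoplus_{\dim s=a}\hH_b(\cV(s))\Rightarrow\hH_{a+b}(\cV_n).
\]
By Lemma~\ref{lem:affine}, translation by~$g$ gives isomorphisms
\begin{equation}\label{eq:pieces}
\hH_b(\cV_{[n]\setminus I})\cong\hH_b(\cV(s(g,I))).
\end{equation}
For fixed~$g$ they are compatible with inclusions among the sets~$I$, including $I=\emptyset$.

We argue by induction on~$j$, and assume the theorem in all degrees $b<j$.

\smallskip\noindent
\textbf{Step 1.} \emph{For large $n$, the edge map $\sE^2_{0j}\to\hH_j(\cV_n)$ is bijective.}

By~\eqref{eq:pieces} and induction, $\hH_b(\cV(s))\to\hH_b(\cV_n)$ is bijective whenever $b<j$ and $\dim s\leq j+2$, provided $n$ is large. For $b<j$ and $1\leq a\leq j+1\leq n-3$, Proposition~\ref{prop:frames} then gives
\[
\sE^2_{ab}\cong\hH_a(\cF_n)\otimes\hH_b(\cV_n)=0.
\]
These terms include all other terms of total degree~$j$, and the sources of all differentials into~$\sE^r_{0j}$ for $r\geq2$.

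\smallskip\noindent
\textbf{Step 2.} \emph{Surjectivity.}

By Step~1, the images of the groups $\hH_j(\cV(v))$ span $\hH_j(\cV_n)$. By Proposition~\ref{prop:frames}, every vertex has the form $v=s(u,\{i\})$ with $u\in\EL_n(R)$. By~\eqref{eq:pieces} and Lemma~\ref{lem:contig}, each of these images equals the image of $\hH_j(\cV_{n-1})$.

\smallskip\noindent
\textbf{Step 3.} \emph{Injectivity.}

Take $n$ so large that Step~2 also applies to $n-1$ and $n-2$. Then $\hH_j(\cV(s))\to\hH_j(\cV(v))$ is surjective for every vertex~$v$ of an edge or triangle~$s$.

Let $s=s(g,\{i,l\})$ be an edge with vertices $v$ and~$v'$. The two surjections from $\hH_j(\cV(s))$ have the same kernel. This follows from~\eqref{eq:pieces}, because conjugation by the transposition matrix of $(i\ l)$ fixes $\cV_{[n]\setminus\{i,l\}}$ pointwise and maps $\cV_{[n]\setminus\{i\}}$ isomorphically onto $\cV_{[n]\setminus\{l\}}$. So there is a unique isomorphism
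\[
\theta_{v'v}\colon\hH_j(\cV(v))\to\hH_j(\cV(v'))
\]
compatible with the two surjections. For a triangle $\{v,v',v''\}$ we have $\theta_{v''v'}\theta_{v'v}=\theta_{v''v}$, since both sides agree after composition with the surjection from the triangle.

As $\cF_n$ is simply connected, the maps~$\theta$ identify all the spaces $\hH_j(\cV(v))$ consistently with a single space~$Y$. The resulting sum map $\sE^1_{0j}\to Y$ factors through~$\sE^2_{0j}$. Hence each $\hH_j(\cV(v))$ injects into $\sE^2_{0j}\cong\hH_j(\cV_n)$. Now take $v=(n,\be_n)$.
\end{proof}

\subsection{The groups $G(A)$}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $n\geq2$. Consider the isomorphism
\[
\theta\colon R^{n+1}\to R^n,\qquad(r_1,\dots,r_{n+1})\mapsto(r_1,\dots,r_{n-1},s_1r_n+s_2r_{n+1}).
\]
The group $\EL_n(R)$ is generated by the upper and lower block-unitriangular automorphisms of $R\oplus R^{n-1}$. Since $\theta$ respects these decompositions, $g\mapsto\theta^{-1}g\theta$ maps $\EL_n(R)$ isomorphically onto $\EL_{n+1}(R)$. Hence $G(A)\cong\EL_n(R)$ for all $n\geq2$. This group is infinite and finitely generated.

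Let $k\geq1$. By Theorem~\ref{thm:stab}, there is $n\geq k+2$ such that $\hH_j(\cV_n)\to\hH_j(\cV_\infty)$ is bijective for $j\leq k-1$. It is then injective on the summand $\hH_j(\cV_n^\circ)$. By Proposition~\ref{prop:crit} and Lemma~\ref{lem:K}, $G(A)\cong\EL_n(R)$ has property~$[T_k]$. As $k$ was arbitrary, $G(A)$ has property~$[T_\infty]$.

Let $a\in A^\times$. By Whitehead's lemma, $\operatorname{diag}(a,a^{-1})\in\EL_2(R)$. Since $a$ commutes with the $s_i$ and~$t_i$, conjugation by~$\theta$ gives $\operatorname{diag}(a,a^{-1},a^{-1})\in\EL_3(R)$. Multiplying by $\operatorname{diag}(a^{-1},a,1)$, we get $\operatorname{diag}(1,1,a^{-1})\in\EL_3(R)$. Conjugating by signed permutation matrices and taking a product, we conclude that the scalar matrix~$a$ lies in~$G(A)$.

A matrix that commutes with all elementary matrices is a scalar in~$Z(R)$. We have $Z(L_{\F_p})=\F_p$ by~\cite{APC11}, and so $Z(R)=Z(A)$. Thus the centre of~$G(A)$ is~$Z(A)^\times$.

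Finally, $R$ is purely infinite simple by Lemma~\ref{lem:pis}, so it is an exchange ring~\cite{Ara04}. Preusser~\cite{Pre22} proved the following for exchange rings and $n\geq3$. If a subgroup $N\leq\GL_n(R)$ is normalised by~$\EL_n(R)$, then there is an ideal~$\mathfrak a$ such that $N$ contains all $e_{ij}(\mathfrak a)$ and has central image in $\GL_n(R/\mathfrak a)$. As $R$ is simple, every proper normal subgroup of~$G(A)$ is central.
\end{proof}

\section{Finiteness properties and groups with large centre}

\subsection{Finitely generated simple rings with prescribed centre}
The next construction encodes infinitely many central elements in a single generator, in the spirit of Hall~\cite{Hal54}.

\begin{prop}\label{prop:ring}
Let a finitely generated group~$\Delta$ act by automorphisms on a countable field~$K$ of characteristic $p>0$. Then there is a finitely generated simple ring~$A$ with centre~$K$ such that the action extends to an action on~$A$ by ring automorphisms. Moreover, $\Delta$ embeds in~$A^\times$.
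\end{prop}
\begin{proof}
Let $H=(\Delta*\langle y\rangle)\times\Z$, where $y$ has infinite order. Enumerate $K^\times=\{\lambda_1,\lambda_2,\dots\}$, allowing repetitions. The elements $\gamma y^m\gamma^{-1}$, with $\gamma\in\Delta$ and $m\geq1$, are pairwise distinct. So we may define $c\colon H\to K^\times$ by
\[
c(\gamma y^m\gamma^{-1},r)=\gamma(\lambda_m)\qquad(\gamma\in\Delta,\ m\geq1,\ r\in\Z),
\]
and $c=1$ elsewhere. The function~$c$ is surjective and constant on the cosets of the factor~$\Z$. It satisfies $c(\gamma h\gamma^{-1})=\gamma(c(h))$ for $\gamma\in\Delta$.

Let $B=\bigotimes_{h\in H}M_2(K)$, the tensor product being taken over~$K$. Write $E_{ij}^h$ for the matrix units of the factor of index~$h$. As a direct limit of full matrix algebras, $B$ is simple with centre~$K$.

For $h\in H$, let $\tau_h$ be the $K$-automorphism of~$B$ given by $E_{ij}^{h'}\mapsto E_{ij}^{hh'}$. For $f\colon H\to K^\times$, let $\delta_f$ be the $K$-automorphism that acts on the factor of index~$h$ as conjugation by $\operatorname{diag}(f(h),1)$. Let $N$ be the group generated by~$\delta_c$ and all the~$\tau_h$. We define $A$ to be the skew group ring
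\[
A:=B\rtimes N=\bigoplus_{\nu\in N}B\nu.
\]
The map $\gamma\mapsto\tau_\gamma$ embeds $\Delta$ in~$A^\times$.

\smallskip\noindent
\emph{Simplicity and centre.}
Each element of~$N$ has the form $\delta_f\tau_h$, with $f$ constant on the cosets of~$\Z$. If it is not the identity, it fails to fix infinitely many tensor factors pointwise, so it is not inner.

We now use the classical argument for outer actions. Suppose that $0\neq a\in B$ and $ba=a\nu(b)$ for all $b\in B$. Then $Ba=aB$ is a non-zero ideal, so $a$ is a unit and $\nu$ is inner. Hence $\nu=1$. It follows that the centraliser of~$B$ in~$A$ is~$K$, and so $Z(A)=K$.

In a non-zero ideal of~$A$, choose a non-zero element $a=\sum_\nu a_\nu\nu$ whose support has minimal size. Multiplying by an element of~$N$ and using the simplicity of~$B$, we may assume that $a_1=1$. For $b\in B$, the element $ba-ab$ has smaller support, so it vanishes. Thus $a\in K$, that is, $a=1$. So $A$ is simple.

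\smallskip\noindent
\emph{Finite generation.}
The group~$N$ is finitely generated. The subring generated by~$N$ and the matrix units of one factor contains all the~$E_{ij}^h$. It therefore contains $\delta_cE_{12}^h\delta_c^{-1}=c(h)E_{12}^h$, and also
\[
c(h)=c(h)E_{12}^hE_{21}^h+E_{21}^h\,c(h)E_{12}^h.
\]
As $c$ is surjective, this subring is all of~$A$.

\smallskip\noindent
\emph{The action.}
Let $\gamma\in\Delta$ act on~$B$ by the given automorphism of~$K$ and by $E_{ij}^h\mapsto E_{ij}^{\gamma h\gamma^{-1}}$. As ring automorphisms of~$B$, we have $\gamma\tau_h\gamma^{-1}=\tau_{\gamma h\gamma^{-1}}$. By the equivariance of~$c$, we also have $\gamma\delta_c\gamma^{-1}=\delta_c$. So $\Delta$ normalises~$N$, and it acts on~$A$ by $b\nu\mapsto\gamma(b)\,(\gamma\nu\gamma^{-1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
(1) By~\cite{Kha26}, the group $\EL_3(L_{\F_2})=\GL_3(L_{\F_2})\cong L_{\F_2}^\times$ is finitely presented. Apply Theorem~\ref{B} with $A=\F_2$.

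(2) A countable group embeds in a finitely generated group~$\Delta$. Apply Proposition~\ref{prop:ring} with $K=\F_2$. By Theorem~\ref{B}, $\Delta\leq A^\times\leq G(A)$, and $G(A)$ is simple with property~$[T_\infty]$.
\end{proof}

\subsection{The answer to Kazhdan's question}
Apply Proposition~\ref{prop:ring} to the trivial group and the rational function field~$\F_2(x)$, and call the resulting ring~$A_0$. Put
\[
\Delta:=G(A_0).
\]
By Theorem~\ref{B}, $\Delta$ is finitely generated and has property~$[T_\infty]$. Its centre $Z=\F_2(x)^\times$ is free abelian of infinite rank.

\begin{proof}[Proof of Theorem~\ref{E}(2)]
The group $\Gamma=\Delta/Z$ is simple by Theorem~\ref{B}. Since $\Delta$ is perfect, the five-term exact sequence gives a surjection $\hH_2(\Gamma,\Q)\to Z_\Q$. So $\hH_2(\Gamma,\Q)$ is infinite-dimensional.

Let $V$ be a unitary representation of~$\Gamma$ with $V^\Gamma=0$. By Fact~\ref{fact:coho}(1) and~(3), there is a spectral sequence
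\[
\sE_2^{ij}=\Hom\big({\textstyle\bigwedge^j}Z_\Q,\hH^i(\Gamma,V)\big)\Rightarrow\hH^{i+j}(\Delta,V)=0.
\]
Induction on~$i$ and Fact~\ref{fact:coho}(4) give $\hH^i(\Gamma,V)=0$ for all~$i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}(1)]
Fix $z\in Z$ with $z\neq1$. Let the infinite cyclic group~$\langle z\rangle$ act on $\Z[1/2]$, with $z$ acting as multiplication by~$2$. Put
\[
M_0:=\Z\Delta\otimes_{\Z\langle z\rangle}\Z[1/2],\qquad M:=\bigoplus_{m\geq1}M_0.
\]
Then $M$ is a countable torsion-free abelian group with an action of~$\Delta$. Since $z$ is central, it acts on all of~$M$ as multiplication by~$2$.

The group ring~$\F_2[M]$ is a commutative domain. Let $K$ be its field of fractions. The group~$\Delta$ acts on~$K$, and $M$ is a $\Delta$-submodule of~$K^\times$. Let $A$ be the ring given by Proposition~\ref{prop:ring} for this action.

The action on~$A$ extends to~$L_A$ by fixing the $s_i$ and~$t_i$. So $\Delta$ acts entrywise on $G:=G(A)$. By Theorem~\ref{B}, $G$ has property~$[T_\infty]$, and its centre is $\Delta$-equivariantly isomorphic to~$K^\times$. In particular $M$ is a $\Delta$-invariant central subgroup of~$G$. Define
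\[
\widetilde\Gamma:=G\rtimes\Delta,\qquad\Gamma:=\widetilde\Gamma/M=(G/M)\rtimes\Delta.
\]
Both groups are finitely generated. The group~$\widetilde\Gamma$ has property~$[T_\infty]$, because $G$ and $\Delta$ do.

The $\Q\Gamma$-module~$M_\Q$ is an infinite direct sum of non-zero submodules, so it is not finitely generated. By Lemma~\ref{lem:FP2}, $\Gamma$ is not of type~$\FP_2(\Q)$.

It remains to prove that $\Gamma$ has property~$[T_\infty]$. Fix a unitary representation $(\rho,V)$ of~$\Gamma$. Let $\mathcal Y$ be the class of $\Gamma$-modules $\Hom(P,V)$, where $P$ is a $\Q\Delta$-module on which $z$ acts as the scalar~$2^r$ for some $r\geq1$. Here $\Gamma$ acts on~$P$ through its quotient~$\Delta$. Since $z$ acts on $\bigwedge^jM_\Q$ as~$2^j$, we have
\begin{equation}\label{eq:class}
\begin{aligned}
\Hom({\textstyle\bigwedge^j}M_\Q,V)&\in\mathcal Y&&\text{for }j\geq1,\\
\Hom({\textstyle\bigwedge^j}M_\Q,Y)&\in\mathcal Y&&\text{for }j\geq0\text{ and }Y\in\mathcal Y.
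\end{aligned}
\end{equation}

\smallskip\noindent
\textbf{Step 1.} \emph{$\hH^i(\widetilde\Gamma,Y)=0$ for all $Y\in\mathcal Y$ and $i\geq0$.}

Let $Y=\Hom(P,V)$. The group~$G$ acts trivially on~$P$, so $\hH^j(G,Y)=\Hom(P,\hH^j(G,V))$, which vanishes for $j\geq1$. Hence
\[
\hH^i(\widetilde\Gamma,Y)\cong\hH^i\big(\Delta,\Hom(P,V^G)\big).
\]
On $\Hom(P,V^G)$, the element $z-1$ acts by composition with $2^{-r}\rho(z)-1$. This operator is invertible on the Hilbert space~$V^G$, because $\rho(z)$ is unitary. Step~1 now follows from Fact~\ref{fact:coho}(2).

\smallskip\noindent
\textbf{Step 2.} \emph{$\hH^i(\Gamma,Y)=0$ for all $Y\in\mathcal Y$ and $i\geq0$.}

For every $\Q\Gamma$-module~$Y$, Fact~\ref{fact:coho}(3) gives a spectral sequence
\begin{equation}\label{eq:last}
\sE_2^{ij}=\hH^i\big(\Gamma,\Hom({\textstyle\bigwedge^j}M_\Q,Y)\big)\Rightarrow\hH^{i+j}(\widetilde\Gamma,Y).
\end{equation}
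Assume the claim in all degrees below~$i$ and for all members of~$\mathcal Y$. Let $Y\in\mathcal Y$. By~\eqref{eq:class}, $\sE_2^{i'j}=0$ for all $i'<i$ and all~$j$. By Fact~\ref{fact:coho}(4), $\hH^i(\Gamma,Y)$ embeds in $\hH^i(\widetilde\Gamma,Y)$, which is zero by Step~1.

\smallskip\noindent
\textbf{Step 3.} \emph{Conclusion.}

Take $Y=V$ in~\eqref{eq:last}. By~\eqref{eq:class} and Step~2, all rows with $j\geq1$ vanish. Therefore
\[
\hH^i(\Gamma,V)\cong\hH^i(\widetilde\Gamma,V)=0\qquad\text{for all }i\geq1.\qedhere
\]
\end{proof}

\end{document}
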